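\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}\newcommand{\pri}{\mathbb P}\newcommand{\apr}{\mathbb A}
\newcommand{\pyr}{\mathbb Y}\newcommand{\refl}{\mathsf R}
\newcommand{\arc}{\mathcal C}\newcommand{\M}{\mathcal M}
\newcommand{\sk}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\area}{area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label={\normalfont(\roman*)},nosep}

\title{Uniqueness of the genus one critical catenoid\\ and of its higher genus analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}

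\begin{document}
\maketitle

\begin{abstract}
For all $n,k\geq2$ we prove that the unit ball contains, up to isometry, exactly one embedded free boundary minimal surface which has prismatic ($k$ even) or antiprismatic ($k$ odd) symmetry of order $4n$, meets the axis in $k$ points, and has a disc as its quotient by the rotations about that axis. Its equivariant index is $\lfloor k/2\rfloor$. In particular, the genus one critical catenoid of Franz, Ketover and Schulz is determined by its topology and symmetry. We also show that it has Morse index six, as they conjectured.
\end{abstract}

\section{Introduction}

A free boundary minimal surface in the Euclidean unit ball $\B^3$ is a compact surface with zero mean curvature which meets $\partial\B^3$ orthogonally along its boundary. Many embedded examples are known, but there are few uniqueness theorems. The flat disc was characterised by Nitsche \cite{Nit}. The critical catenoid was characterised among symmetric embedded annuli by McGrath \cite{McG}, and recently among all embedded annuli by Parise and Zhu \cite{PZ}. For other topological types it is usually unknown whether different constructions lead to the same surface.

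Gluing methods produce stackings of $k$ nearly parallel discs, with consecutive discs joined by $n$ ribbons, provided that $n$ is large in terms of $k$. This is due to Folha--Pacard--Zolotareva \cite{FPZ} for $k=2$, to Kapouleas--Wiygul \cite{KW17} for $k=3$ and to Carlotto--Schulz--Wiygul \cite{CSW} in general. Min-max methods reach small values of $n$ when $k=2$ \cite{FrS} or $k=3$ \cite{CFS}. Using a two-parameter sweepout, Franz, Ketover and Schulz \cite[Theorem~1.1]{FKS} obtained the case $(n,k)=(2,4)$, the \emph{genus one critical catenoid} $\Theta$. It has two boundary components, equivariant index $2$, first nonzero Steklov eigenvalue $1$, and area strictly between that of the critical catenoid and $2\pi$. We extend their theorem to all $n$ and $k$ and complement it with uniqueness.

We write $\R^3=\C\times\R$ and $\refl w=e^{i\pi/n}\bar w$. The pyramidal group $\pyr_n$ is generated by the reflections across the planes $\R\times\R$ and $e^{i\pi/n}\R\times\R$, and $\Z_n\subset\pyr_n$ is its subgroup of rotations. Let $G$ be generated by $\pyr_n$ and
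\[
\iota(w,x_3)=\begin{cases}(w,-x_3)&\text{if $k$ is even,}\\(\refl w,-x_3)&\text{if $k$ is odd.}\end{cases}
\]
Thus $G$ is the prismatic group $\pri_n$ or the antiprismatic group $\apr_n$, respectively. We say that a connected, properly embedded, $G$-equivariant surface $\Sigma\subset\B^3$ has \emph{type $(n,k)$} if it meets the $x_3$-axis in exactly $k$ points and $\Sigma/\Z_n$ is a topological disc.

\begin{theorem}\label{thm:main}
For all integers $n,k\geq2$ there exists, up to isometry, exactly one free boundary minimal surface $\Xi_{n,k}\subset\B^3$ of type $(n,k)$. It satisfies the following.
\begin{enumerate}
\item For even $k$ it has genus $\frac12(n-1)(k-2)$ and $n$ boundary components. For odd $k$ it has genus $\frac12(n-1)(k-1)$ and connected boundary.
\item Its $G$-equivariant index is $\lfloor k/2\rfloor$, its $\pyr_n$-equivariant index is $k$, and its $\pyr_n$-equivariant nullity is zero.
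\item $\area(\Xi_{n,k})<\area(\Xi_{n,k+2})<n\pi$.
\item Its first nonzero Steklov eigenvalue is $1$.
\end{enumerate}
\end{theorem}

The surface $\Xi_{2,2}$ is the critical catenoid, so \cite[Theorem~1.1]{FKS} is contained in the case $(n,k)=(2,4)$. In the following cases the type is forced by topology and symmetry.

\begin{theorem}\label{thm:theta}
Up to isometry, $\B^3$ contains exactly one embedded free boundary minimal surface in each of the following classes:
\begin{enumerate}
\item $\pri_2$-equivariant with genus one and two boundary components;
\item $\pri_n$-equivariant with genus zero and $n\geq3$ boundary components;
\item $\apr_n$-equivariant with genus $n-1\geq1$ and connected boundary.
\end{enumerate}
The surface $\Theta$ in class {\normalfont(i)} has Morse index $6$ and nullity $3$.
\end{theorem}

The value $6$ was conjectured in \cite[\S\,1]{FKS}. Karpukhin--Schulz \cite{KS} and Tran \cite{Tra} recently proved that the surfaces in class (ii) have index $2n$, and \cite{KS} also shows that those in class (iii) with $n=2$ have index $5$. That the various constructions in class (ii) agree is stated as an expectation in \cite[Remark~1.2]{KS}.

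The stackings of \cite{CSW} have type $(n,k)$ by the proof of Lemma~2.1 therein, so they coincide with $\Xi_{n,k}$. For them, \cite[Theorem~1.1]{CSW} gives the lower bound $\lfloor k/2\rfloor$ on the equivariant index, and the upper bound $2k-1$ or $2k-2$ on equivariant index plus nullity. For $n=2$, existence falls within the scope of the eigenvalue optimization of Karpukhin--Kusner--McGrath--Stern \cite{KKMS}; see \cite[\S\,1.2]{KMS}, where such surfaces are proposed as analogues of the Lawson surfaces. Property (iv) is covered by the methods of Kusner--McGrath \cite{KM}. To our knowledge, the new statements are uniqueness for $(n,k)\neq(2,2)$, existence for $n\geq3$ and $k\geq4$ with no largeness assumption, the exact equivariant index and nullity for general $k$, and the Morse index of $\Theta$.

We now outline the proof. A fundamental domain for $\pyr_n$ is conformally a half-disc with $k$ marked points $p$ on its diameter. We minimize the Dirichlet energy for fixed $p$ and then maximize the minimal value $F(p)$. Critical points of $F$ correspond exactly to the minimal surfaces of type $(n,k)$. The main step is to show that \emph{every} critical point is a strict local maximum, which amounts to a sharp lower bound on the equivariant index. In \cite{FKS} such a bound comes from the nodal domains of the Jacobi field $\sk{x,\nu}$. We use instead the complex Jacobi field $\sk{x,\nu}+i\nu_3$. Along the level curves of its argument, the second variation reduces to a sum of one-dimensional forms, whose index is given by a winding number. A blow-up analysis shows that the maximization cannot get stuck near the boundary of the moduli space. Hence $F$ attains its maximum, and a mountain pass argument excludes a second critical point.

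\begin{remark}
Maximizing over conformal structures is in the spirit of \cite{FS,KKMS}, and marked half-planes with Schwarz--Christoffel data appear in \cite{WW}. Our upper index bounds use the comparison of area and energy from \cite{EM,FS,Lim}, made equivariant in \cite{KS}. The nodal domain arguments on a triangle follow \cite{CS,McG,KM,KW20}. We do not determine the full Morse index of $\Xi_{n,k}$ in general.
\end{remark}

The remaining sections have the following content.
\begin{itemize}[nosep]
\item Section~\ref{sec:harmonic} introduces $F$ and identifies its critical points.
\item Section~\ref{sec:surfaces} treats topology, Steklov spectrum and index of surfaces of type $(n,k)$.
\item Section~\ref{sec:degeneration} rules out degeneration of the conformal structure.
\item Section~\ref{sec:proof} completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:theta}.
\end{itemize}

\section{Harmonic maps with reflection symmetries}\label{sec:harmonic}

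\subsection{Maps into a wedge}

Let $\gamma=1/n$, $\alpha=\pi/n$ and $W=\{re^{i\theta}:r\geq0,\ 0\leq\theta\leq\alpha\}$. Consider finitely many points on the real axis, called \emph{vertices}. The complementary intervals, called \emph{edges}, are labelled alternately by the lines $L_+=\R$ and $L_-=e^{i\alpha}\R$. A vertex is \emph{positive} if the edge to its right is labelled $L_+$, and \emph{negative} otherwise. Given an edge labelled $L$ and $w\in W$, let $w^\parallel\geq0$ and $w^\perp\geq0$ be the components of $w$ along the ray $L\cap W$ and along its inner normal. Outward conormals are denoted by $\eta$.

A \emph{wedge map} is a harmonic map $w\not\equiv0$ of locally finite energy from a relatively open, connected subset of the closed upper half-plane to $W$, such that $w^\perp=0=\partial_\eta w^\parallel$ on each edge. It extends harmonically across each edge by reflection. The holomorphic function $\varphi_w=4\,\partial_zw\,\partial_z\bar w$ is real on the edges, and we extend it by Schwarz reflection. Replacing $w$ by $\refl w$ interchanges the labels and preserves $\varphi_w$.

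\begin{lemma}\label{lem:vertex}
Let $w$ be a wedge map.
\begin{enumerate}
\item If $0$ is a positive vertex, then $w=z^\gamma f_1(z)+\overline{z^{1-\gamma}f_2(z)}$ near $0$, where $f_1,f_2$ are holomorphic, real on $\R$, and $f_1(0)>0$. In particular, $\varphi_w$ has at most a simple pole at $0$, with real residue $4\gamma(1-\gamma)f_1(0)f_2(0)$.
\item If the residue vanishes at some vertex, then the image of $w$ is not contained in a line.
\item If $w^\parallel$ vanishes at a point of an edge, then this component vanishes identically, $n=2$, and the image of $w$ is contained in a line.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $\sigma=z^\gamma$, successive reflections extend $w$ to a punctured disc, and the puncture is removable since the energy is finite. The relations $w(e^{2i\alpha}\sigma)=e^{2i\alpha}w(\sigma)$ and $w(\bar\sigma)=\overline{w(\sigma)}$ give the expansion. On the two adjacent edges, $w^\parallel\geq0$ reads
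\[
f_1(0)|z|^\gamma\pm f_2(0)|z|^{1-\gamma}+O(|z|^{1+\gamma})\geq0.
\]
So either $f_1(0)>0$ or $f_1(0)=f_2(0)=0$. The second case contradicts Hopf's lemma for the positive harmonic function $\sk{w,e^{i\alpha/2}}$. This proves (i). If the residue vanishes, the leading term is $f_1(0)z^\gamma$, which gives (ii). For (iii), the strong maximum principle yields $w^\parallel\equiv0$, and $W\cap L^\perp\neq\{0\}$ only if $n=2$.
\end{proof}

\subsection{Minimizing the energy}

Let $D=\{|z|\leq1,\ \Im z\geq0\}$, with diameter $I=[-1,1]$ and semicircle $\arc$, and let $z^*=-\bar z$. The set
\[
T=\{p\in\R^k:-1<p_1<\dots<p_k<1,\ p_{k+1-j}=-p_j\}
\]
is convex of dimension $\lfloor k/2\rfloor$. Given $p\in T$, we use the $p_j$ as vertices in $I$ and label the edge containing $1$ by $L_+$. Let $H_p$ be the space of all $w\in H^1(D,\C)$ whose trace on each edge lies in the corresponding line. Let $H_{\rm odd}$ be the space of all $h\in H^1(D,\R)$ with $h(z^*)=-h(z)$. We define
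\begin{gather*}
\mathcal A_p=\{u=(w,h)\in H_p\times H_{\rm odd}:\ u(z^*)=\iota u(z),\ |u|=1\text{ on }\arc\},\\
E(u)=\frac12\int_D|\nabla u|^2,\qquad F(p)=\inf_{\mathcal A_p}E.
\end{gather*}
We call $(w,h)$ \emph{positive} if $w$ has values in $W$ and $h\geq0$ on $\{\Re z\geq0\}$. Let $\M_p$ be the set of positive minimizers of $E$ in $\mathcal A_p$. The Euler--Lagrange equations are
\begin{equation}\label{eq:EL}
\Delta u=0\ \text{ in }D,\qquad\partial_\eta u=mu\ \text{ on }\arc,\qquad\partial_\eta h=\partial_\eta w^\parallel=0\ \text{ on the edges},
\end{equation}
for some function $m$. We set $B_m(\phi)=\int_D|\nabla\phi|^2-\int_\arc m|\phi|^2$.

The space $H_p\times H_{\rm odd}$ splits into pointwise orthogonal \emph{blocks}. For $n\geq3$ these are its two factors. For $n=2$ we further split $H_p$ into real and imaginary parts. Given a smooth $m>0$, a \emph{ground state} of a block is a minimizer of $\int_D|\nabla\phi|^2/\int_\arc m|\phi|^2$ in that block.

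Let $f$ be the continuous $\pi$-periodic function which is the identity on $[0,\alpha]$ and affine on $[\alpha,\pi]$. Since $\alpha\leq\pi/2$, the \emph{folding map} $re^{i\theta}\mapsto re^{if(\theta)}$ from $\C$ to $W$ is $1$-Lipschitz. It preserves the norm, maps each of $L_\pm$ into itself and commutes with $\refl$.

\begin{lemma}\label{lem:ground}
In each block the ground state is unique up to scaling and can be chosen positive. Every nonzero positive eigenfunction is a ground state.
\end{lemma}

\begin{proof}
For scalar blocks this is classical. Let $n\geq3$ and let $\phi\in H_p$ be a ground state. Folding gives a positive ground state with the same modulus. By Lemma~\ref{lem:vertex}\,(iii), $\phi$ does not vanish at any interior point of an edge. Evaluation at such a point thus embeds the eigenspace in a line. Two nonzero positive eigenfunctions do not vanish on $\arc\setminus I$ by Hopf's lemma, and they are not orthogonal because $W$ is acute.
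\end{proof}

\begin{lemma}\label{lem:min}
Let $p\in T$.
\begin{enumerate}
\item $\M_p$ is nonempty. Every $u\in\M_p$ is continuous, smooth away from the vertices, and solves \eqref{eq:EL} with $m>0$. Moreover, $B_m\geq0$ on $H_p\times H_{\rm odd}$ and $\int_\arc m=2F(p)<\pi$.
\item A positive solution $u\in\mathcal A_p$ of \eqref{eq:EL} with smooth $m>0$ and with nonzero component in every block belongs to $\M_p$.
\item One can fix a ground state $\phi_j$ in each block such that $\M_p$ consists of the maps $\sum_j\sqrt{\lambda_j}\,\phi_j$, where $(\lambda_j)$ ranges over a convex set.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $u_0=(e^{i\alpha/2}\Im z,\Re z)$ lies in $\mathcal A_p$, so a minimizer exists by the direct method. Folding $w$ and replacing $h$ by $\operatorname{sgn}(\Re z)|h|$ makes it positive. By symmetric criticality, any $u\in\M_p$ solves \eqref{eq:EL} weakly. Weakly harmonic maps from a surface with free boundary on a round sphere are smooth \cite{Sch,LP}. This applies along $\arc$, and at $\pm1$ after a reflection. Since $h(i)=0$, we have $w\not\equiv0$, so Lemma~\ref{lem:vertex} applies at the vertices. Hopf's lemma for $|u|^2$ gives $m>0$. Testing \eqref{eq:EL} with $u$ gives $\int_\arc m=2F(p)$. Also $F(p)<E(u_0)=\pi/2$, because $u_0$ does not solve \eqref{eq:EL}.

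If $u$ has a nonzero component in some block, then $B_m\geq0$ on that block by Lemma~\ref{lem:ground}. A vanishing component can only be $h$ or, if $n=2$ and $k$ is even, one of $\Re w$ and $\Im w$. In these cases the ground state $\phi$ of the block satisfies $\phi(z^*)=\iota\phi(z)$. Hence $(u+t\phi)/\sqrt{1+t^2|\phi|^2}$ lies in $\mathcal A_p$. Its energy is $E(u)+\frac12t^2B_m(\phi)+o(t^2)$, so $B_m(\phi)\geq0$. This proves (i).

For any solution $u\in\mathcal A_p$ of \eqref{eq:EL} and any $u'\in\mathcal A_p$ we have $2E(u')-2E(u)=B_m(u')$. Together with Lemma~\ref{lem:ground} this proves (ii). For $u,u'\in\M_p$ it shows that each component of $u'$ is a multiple of the ground state for the weight $m$ of $u$. The energy and the constraints are linear in $(\lambda_j)$, which proves (iii).
\end{proof}

In the next lemma we use the coordinates $s+it=\log\frac{1+z}{1-z}$. They identify $D\setminus\{\pm1\}$ with a strip, in which $I$ is $\{t=0\}$ and $\arc$ is $\{t=\pi/2\}$.

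\begin{lemma}\label{lem:monotone}
Let $u=(w,h)\in\M_p$. Then $|w|$ is nonincreasing along $\arc$ from $i$ to $\pm1$. If $h\not\equiv0$, then $dh$ has no zeros in $D$, the map $u$ is injective, and for every unit vector $e\in W$ with $y:=\sk{w,e}\not\equiv0$ we have
\begin{equation}\label{eq:J}
J_e:=h_sy_t-h_ty_s>0\quad\text{in }D\setminus I.
\end{equation}
\end{lemma}

\begin{proof}
If $h\equiv0$, then $|w|=1$ on $\arc$. So assume $h\not\equiv0$. The conjugate function $h^*$, defined by $h^*_t=h_s$ and $h^*_s=-h_t$, can be chosen to vanish on $I$. Along $\arc$ the sign of $h^*_s$ is that of $-h$, so $h^*\geq0$ there. By Hopf's lemma, $h_s>0$ on $\{t=0\}$.

We have $y>0$ in $D\setminus I$ by the maximum principle and \eqref{eq:EL}. Define $\Psi\in C^0(D)$ by
\[
\Psi_t=yh_s-hy_s,\qquad\Psi_s=hy_t-yh_t.
\]
By \eqref{eq:EL} we may normalize $\Psi=0$ on $\arc$. On an edge, $w_t$ is a nonnegative multiple of the inner normal of $W$, so $y_t\geq0$. Hence $\Psi_s=hy_t$ is nonpositive on the left half of $I$ and nonnegative on the right half, and $\Psi\leq0$ on $I$. In the interior, $\operatorname{div}(y^{-2}\nabla\Psi)=0$. Moreover, $\Psi\not\equiv0$ since $h/y$ is not constant. Hopf's lemma gives
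\begin{equation}\label{eq:torque}
yh_s-hy_s>0\quad\text{on }\{t=\pi/2\}.
\end{equation}
At a given point of this line choose $e=w/|w|$. Since $|w|^2+h^2=1$, the left-hand side of \eqref{eq:torque} then equals $h_s/|w|$. This proves the first claim. The maximum principle now gives $h_s>0$ on the whole strip. Also $\partial_\eta h=mh\neq0$ at $\pm1$.

The function $J_e/(h_s^2+h_t^2)=-\Im(\partial_zy/\partial_zh)$ is therefore harmonic. It is nonnegative on the edges, positive on $\arc\setminus I$ by \eqref{eq:torque}, and of order $O(|z-p_j|^{\gamma-1})$ at the vertices. The Phragm\'en--Lindel\"of principle yields \eqref{eq:J}. Finally, each level set of $h$ other than $\{\pm1\}$ is a graph over $t\in[0,\pi/2]$, along which $dy/dt=J_e/h_s$. So $u$ is injective.
\end{proof}

\subsection{Critical points}

Let $\varphi_u=|u_x|^2-|u_y|^2-2i\sk{u_x,u_y}=\varphi_w+4(\partial_zh)^2$, where $z=x+iy$. For $u\in\M_p$, let $c(u)\in\R^k$ be the vector of residues of $\varphi_u$ at the vertices. These are also the residues of $\varphi_w$, since $h$ extends harmonically across $I$. By symmetry, $c_{k+1-j}=-c_j$. We call $p$ \emph{critical} if $c(u)=0$ for some $u\in\M_p$.

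\begin{lemma}\label{lem:variation}
Locally uniformly in $p\in T$, and for $p'\in T$ close to $p$,
\begin{align}
F(p')&\leq F(p)+\tfrac\pi2\sk{c(u),p'-p}+C|p'-p|^2&&\text{if }u\in\M_p,\label{eq:var1}\\
F(p')&\leq(1+C|p'-p|^2)E(u)&&\text{if $u\in\mathcal A_p$ and }\varphi_u=0.\label{eq:var2}
\end{align}
The function $F$ is continuous, each set $c(\M_p)$ is convex, and $\{(p,c(u)):p\in T',\,u\in\M_p\}$ is compact for every compact $T'\subset T$.
\end{lemma}

\begin{proof}
Let $\xi=\sum_j(p_j'-p_j)\chi(|z-p_j|)$, where $\chi$ is a cutoff function with small support which equals $1$ near $0$. For $u\in\mathcal A_p$, the map $u\circ(\mathrm{id}+\xi)^{-1}$ lies in $\mathcal A_{p'}$. By a change of variables its energy is
\[
E(u)-\Re\int_D\varphi_u\,\partial_{\bar z}\xi+O(|p'-p|^2)E(u).
\]
This gives continuity and \eqref{eq:var2}, and the Cauchy--Pompeiu formula gives \eqref{eq:var1}. Convexity follows from Lemma~\ref{lem:min}\,(iii), as $\varphi_u$ is linear in $(\lambda_j)$. If $p^\ell\to p$ in $T$, then any $u^\ell\in\M_{p^\ell}$ subconverge weakly to an element of $\M_p$. The residues converge because they are contour integrals.
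\end{proof}

A connected, embedded, $\pyr_n$-equivariant minimal surface which is not flat is orthogonal to the mirror planes, and hence to the $x_3$-axis. We use this without further comment.

\begin{proposition}\label{prop:critical}
If $p$ is critical, then exactly one $u\in\M_p$ satisfies $c(u)=0$. This map is conformal, and the $\pyr_n$-orbit of $u(D)$ is a free boundary minimal surface of type $(n,k)$ with area $2nF(p)$. Up to isometry, every free boundary minimal surface of type $(n,k)$ arises in this way.
\end{proposition}

\begin{proof}
Let $c(u)=0$. Then $\varphi_u\,dz^2$ is holomorphic on the unit disc, and real along the unit circle by \eqref{eq:EL}. It extends to the Riemann sphere and therefore vanishes. Since there are vertices of both signs, Lemma~\ref{lem:vertex}\,(i) shows that $\partial_zw\not\equiv0$ and $\partial_z\bar w\not\equiv0$. Thus $h\not\equiv0$. By Lemma~\ref{lem:monotone}, $u$ is injective and is a conformal immersion away from the vertices.

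By Lemma~\ref{lem:vertex}\,(ii), the maximum principle and Hopf's lemma, $w$ maps $D\setminus I$ to the interior of $W$ and does not vanish on the edges. Also $|u|<1$ off $\arc$. So $2n$ reflected copies of $u$ fit together to an injective map. At a positive vertex it has the form $(f_1(0)\sigma,\text{const})+O(|\sigma|^2)$ with $\sigma=(z-p_j)^\gamma$, and similarly at a negative one. Hence it is a proper minimal embedding, and it meets $\partial\B^3$ orthogonally by \eqref{eq:EL}. Its quotient by $\Z_n$ is the double of $D$ along $I$, so it has type $(n,k)$. It is not flat since $k\geq2$.

If also $c(u')=0$, then $u'=\Lambda u$ for a nonnegative diagonal matrix $\Lambda$ by Lemma~\ref{lem:min}\,(iii). Both maps are conformal. A quadratic form on $\R^3$ which is a multiple of the metric on more than two planes is a multiple of the metric. Hence $\Lambda$ is a multiple of the identity, and $u'=u$.

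Conversely, let $\Sigma$ be a free boundary minimal surface of type $(n,k)$. We identify $\Sigma/\Z_n$ conformally with the unit disc so that $G/\Z_n$ acts linearly and the reflections in $\pyr_n$ act by $z\mapsto\bar z$. This gives a conformal parametrization $u=(w,h)$ of $\Sigma\cap(W\times\R)$ by $D$. The involution $\iota$ preserves this piece and acts nontrivially on it, so it acts by $z\mapsto z^*$.

By the two-piece property \cite{LM}, every plane through the origin divides a nonflat embedded free boundary minimal surface in $\B^3$ into exactly two components. Passing to the quotient by $\pyr_n$, the set $\{h>0\}$ is connected. As $h$ is odd, we may assume that $h\geq0$ on $\{\Re z\geq0\}$. After replacing $w$ by $\refl w$ if necessary, $u$ is a positive solution of \eqref{eq:EL} in some $\mathcal A_p$. Then $u\in\M_p$ by Lemma~\ref{lem:min}\,(ii), and $c(u)=0$ by conformality.
\end{proof}

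\section{Surfaces with prismatic or antiprismatic symmetry}\label{sec:surfaces}

\subsection{Topology and Steklov spectrum}

\begin{lemma}\label{lem:topology}
A free boundary minimal surface of type $(n,k)$ has the topology stated in Theorem~\ref{thm:main}\,{\normalfont(i)}. The surfaces in the three classes of Theorem~\ref{thm:theta} have type $(2,4)$, $(n,2)$ and $(n,3)$, respectively, in the first case after permuting the coordinates.
\end{lemma}

\begin{proof}
The Riemann--Hurwitz formula gives $\chi=n-(n-1)k$. The ends of $u(\arc)$ lie on the same side of the wedge if $k$ is even, and on different sides if $k$ is odd. This yields $n$ boundary components or one, respectively.

In class (i), the part of the surface in an octant is a pentagon with exactly one edge on $\partial\B^3$ \cite[proof of Proposition~3.2]{FKS}. Let $P_1,\dots,P_4$ be the coordinate planes containing the other edges, in order. Consecutive planes differ, all three planes occur by connectedness, and $P_1\neq P_4$ as there are two boundary components. Up to reversing the order, $P_1=P_3$. Doubling the pentagon across $P_4$ shows that the surface has type $(2,4)$ with axis $P_1\cap P_2$.

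In class (ii), capping off the boundary gives a sphere on which $\Z_n$ acts freely except for two fixed points. As $n\geq3$, the $n$ boundary components form one free orbit. So the quotient is a disc and $k=2$.

In class (iii), let the quotient have genus $g'$ and $k'$ branch points. Then $2ng'=(n-1)(3-k')$. An unbranched cyclic cover would have $n$ boundary components, so $k'\geq1$. Hence $g'=0$ and $k'=3$.
\end{proof}

For the rest of this section, $\Sigma$ is a free boundary minimal surface of type $(n,k)$. We identify $\Sigma\cap(W\times\R)$ with $D$ by Proposition~\ref{prop:critical}. The set $D'=D\cap\{\Re z\geq0\}$ is a triangle with sides in $I$, $\arc$ and $i\R$. Since the graph $K_{3,3}$ is not planar,
\begin{equation}\label{eq:triangle}
\text{two disjoint, connected, open subsets of $D'$ cannot both meet all three sides.}
\end{equation}

\begin{proposition}\label{prop:steklov}
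If $0\neq\phi\in H^1(D)$ satisfies $\phi(z^*)=\phi(z)$ and $\int_\arc m\phi=0$, then $B_m(\phi)>0$. The first nonzero Steklov eigenvalue of $\Sigma$ is $1$.
\end{proposition}

\begin{proof}
If the first claim fails, there is a sign-changing $G$-invariant Steklov eigenfunction with eigenvalue at most $1$. Each of its nodal domains in $D'$ meets $\arc$, so by \eqref{eq:triangle} one of them misses $I$ or $i\R$. Restricting to this domain and extending evenly or oddly, respectively, we obtain a nonzero element of a block with $B_m\leq0$. By Lemma~\ref{lem:min}\,(i) it is a ground state. This is impossible, as it vanishes on an open set.

Now let $\phi$ be a Steklov eigenfunction with eigenvalue less than $1$. On either side of a mirror plane, the distance to that plane is a positive eigenfunction with eigenvalue $1$. Hence the odd part of $\phi$ vanishes, and $\phi$ is $\pyr_n$-invariant. It is even on $D$ since $B_m\geq0$ on $H_{\rm odd}$, and therefore constant by the first claim.
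\end{proof}

\subsection{Equivariant index}

Let $\nu$ be a unit normal and $A$ the second fundamental form of $\Sigma$. The second variation of area along $v\nu$ is
\[
Q(v)=\int_\Sigma\bigl(|\nabla v|^2-|A|^2v^2\bigr)-\int_{\partial\Sigma}v^2.
\]
Equivariant index and nullity are those of $Q$ on the equivariant fields $v\nu$. For $\pyr_n$, equivariance means that $v$ is invariant. The functions $\nu_j$ and $\sk{x,\nu}$ are annihilated by $\mathcal L=\Delta+|A|^2$, and $\sk{x,\nu}$ vanishes on $\partial\Sigma$. By \cite[Theorem~3.1]{FS}, $Q(\nu_j)=-2\int_\Sigma\nu_j^2<0$. Since $J_e$ is the Jacobian of the projection along $ie$, \eqref{eq:J} allows us to choose $\nu$ such that
\begin{equation}\label{eq:normal}
\sk{\nu,(ie,0)}>0\quad\text{in $D\setminus I$ for all unit vectors $e\in W$.}
\end{equation}

\begin{proposition}\label{prop:lower}
The $\pyr_n$-equivariant index of $\Sigma$ is at least $k$.
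\end{proposition}

\begin{proof}
The surface $\Sigma$ extends analytically beyond its boundary \cite{Lew}, so the local expansions below also hold at boundary points. Consider the $\pyr_n$-invariant function $\zeta=\sk{x,\nu}+i\nu_3$. Away from its zeros we write locally $\zeta=|\zeta|e^{i\vartheta}$. Then $\mathcal L\zeta=0$ becomes
\begin{equation}\label{eq:polar}
\operatorname{div}(|\zeta|^2\nabla\vartheta)=0,\qquad\mathcal L|\zeta|=|\zeta||\nabla\vartheta|^2.
\end{equation}

\emph{Step 1: the zeros of $\zeta$.} These are the points whose tangent plane contains the $x_3$-axis. None lies on $I$. Indeed, $\nu_3=\pm1$ at the vertices, while on an edge $\nu$ lies in the mirror plane and $w\neq0$.

Let $a\in D$ be a zero. Rotate about the axis so that $a=(a_1,0,a_3)$ with $a_1>0$. By \eqref{eq:normal}, $\nu(a)=(0,1,0)$. Near $a$ the surface is a graph $x_2=f(x_1,x_3)$, and the leading Taylor term of $f$ is a harmonic polynomial of degree at least $2$. The function $\zeta$ is a positive multiple of $f-x_1\partial_1f-x_3\partial_3f-i\partial_3f$. Its leading term is therefore the image of the leading term of $\nabla f$ under a real linear map of determinant $a_1>0$. Consequently, in polar coordinates at $a$, the angle $\vartheta$ is smooth up to the origin with nonzero angular derivative. With respect to the orientation given by $\nu$, this derivative has \emph{the same sign at all zeros}.

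In particular, there are finitely many zeros. The level curves of $\vartheta$ issuing from $a$ in $D$ are parametrized by $\vartheta\in\Gamma_a$. If $a\notin\arc$, then $\Gamma_a$ is a circle of length $\pi N_a$ with $N_a$ even. If $a\in\arc$, then $\Gamma_a$ is an interval whose ends correspond to $\arc$. Its length is $\pi N_a$ for an integer $N_a$, because $\Re\zeta=0$ on $\arc$.

\emph{Step 2: a stream function.} By \eqref{eq:polar}, the smooth form $|\zeta|^2{*}d\vartheta=\Im(\bar\zeta\,{*}d\zeta)$ is closed. It vanishes along $I$ by symmetry. Define $S$ on $D$ by $dS=\pm|\zeta|^2{*}d\vartheta$ and $S|_I=0$. By Step~1 we can choose the sign so that every zero of $\zeta$ is a strict local maximum of $S$.

The angle $\vartheta$ is not constant, since $\Re\zeta$ vanishes on $\arc$ but not at the vertex $p_k$. Away from the zeros, $\operatorname{div}(|\zeta|^{-2}\nabla S)=0$, and $\partial_\eta S=0$ on $\arc$. So $S$ has no local minimum in $D\setminus I$, and $S>0$ there. It follows that $\vartheta$ is monotone along $I$. At both ends of $I$ we have $\vartheta\in\frac\pi2+\pi\Z$. By Lemma~\ref{lem:vertex}\,(i), the sign of $\Im\zeta=\nu_3$ alternates at the $k$ vertices. Thus $\int_I|d\vartheta|\geq(k-1)\pi$.

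The gradient trajectories of $S$ are the level curves of $\vartheta$, and $\arc$ is invariant under the gradient flow. We call the critical points of $S$ with $\zeta\neq0$ \emph{saddles}. At a saddle $q$, the leading term of $\vartheta-\vartheta(q)$ is a harmonic polynomial. Hence the level set through $q$ consists of finitely many trajectories, alternately ascending and descending. Saddles are isolated, and by Step~1 they do not accumulate at the zeros. So all but finitely many trajectories run from $I$ to a zero of $\zeta$. This gives
\begin{equation}\label{eq:winding}
\sum_aN_a=\frac1\pi\int_I|d\vartheta|\geq k-1.
\end{equation}

\emph{Step 3: test functions.} Let $\mathcal T_a$ be spanned by the eigenfunctions of $-d^2/d\vartheta^2$ on $\Gamma_a$ with eigenvalue at most $1$, with Dirichlet conditions if $a\in\arc$. Its dimension is $N_a+1$ if $a\notin\arc$, and $N_a$ if $a\in\arc$. Given $(g_a)\in\bigoplus_a\mathcal T_a$, we set $g=g_a(\vartheta)$ on the trajectories which end at $a$. We want $g$ to extend continuously to the complement of the zeros in $D\setminus I$ and to vanish on $\arc$.

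To arrange this we go through the saddles $q\notin I$ in order of decreasing $S(q)$. Assume that on $\{S>S(q)\}$ the function $g$ is locally a Lipschitz function of $\vartheta$ and vanishes on $\arc$. The descending trajectories divide a neighbourhood of $q$ into sectors. Each sector contains one ascending trajectory, and the flow extends $g$ to the sector as a Lipschitz function of $\vartheta$. Let $r_q$ be the number of ascending trajectories in $D$ which are not contained in $\arc$. If $q\notin\arc$, we require that $g$ takes the same value on all of them. If $q\in\arc$, we require that $g$ vanishes on them. These are $d_q=r_q-1$ and $d_q=r_q$ linear conditions, respectively. They ensure that our assumption persists down to the next critical level.

To count the conditions, we follow $\chi(\{S>\lambda\})-\chi(\{S>\lambda\}\cap\arc)$ as $\lambda$ decreases from $\max S$ to $0$. Its initial and final values are $0$. It increases by $1$ at a zero off $\arc$ and does not change at a zero on $\arc$. At a saddle off $\arc$ it changes by $1-r_q=-d_q$. At a saddle on $\arc$ with $r'$ ascending trajectories in $\arc$, it changes by $(1-r_q-r')-(1-r')=-d_q$. So $\sum_qd_q$ equals the number of zeros off $\arc$. By \eqref{eq:winding}, the admissible functions $g$ form a space of dimension at least $k-1$.

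\emph{Step 4: the second variation.} An admissible $g$ is bounded and satisfies $|\nabla g|\leq C|\nabla\vartheta|$. Hence $v=|\zeta|g$ extends to a $\pyr_n$-invariant Lipschitz function on $\Sigma$ which vanishes on $\partial\Sigma$. We integrate by parts using \eqref{eq:polar}. Then we pass to the coordinates $(\vartheta,S)$, whose Jacobian is $|\zeta|^2|\nabla\vartheta|^2$, and obtain
\[
\frac{Q(v)}{2n}=\int_D|\zeta|^2\bigl(|\nabla g|^2-g^2|\nabla\vartheta|^2\bigr)=\sum_aS(a)\int_{\Gamma_a}\bigl((g_a')^2-g_a^2\bigr)\,d\vartheta\leq0.
\]
Each such $v$ is $Q$-orthogonal to $\nu_3$, and $Q(\nu_3)<0$. So $Q\leq0$ on a space of dimension at least $k$. If an element of this space is $L^2$-orthogonal to all invariant eigenfunctions with negative eigenvalue, then it lies in the kernel of $Q$. In that case it has no $\nu_3$-component. It then satisfies both the Dirichlet and the Robin condition on $\partial\Sigma$, and vanishes by unique continuation. This proves the claim.
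\end{proof}

For upper bounds we recall the comparison of area and energy (see \cite[\S\,6]{FS} and \cite{Lim,KS}). Let $\mathcal Q$ be the space of real parts of holomorphic quadratic differentials on $\Sigma$ which are real along $\partial\Sigma$. If $v$ is smooth and $vA$ is $L^2$-orthogonal to $\mathcal Q$, then there is a tangential field $X$, tangent to $\partial\Sigma$, such that the variation $V=v\nu+X$ preserves the conformal class to first order. For such $V$,
\begin{equation}\label{eq:comparison}
Q(v)=\int_\Sigma|\nabla V|^2-\int_{\partial\Sigma}|V|^2.
\end{equation}
By averaging, we can give $V$ the same parity as $v\nu$ under the symmetries considered below.

\begin{proposition}\label{prop:index}
$\Sigma$ has $\pyr_n$-equivariant index $k$, $\pyr_n$-equivariant nullity $0$ and $G$-equivariant index $\lfloor k/2\rfloor$.
\end{proposition}

\begin{proof}
A $\pyr_n$-invariant element of $\mathcal Q$ comes from a differential $\varphi\,dz^2$ on the unit disc with at most simple poles at the $p_j$, which is real along $I$ and along the unit circle. It is determined by its residues $c\in\R^k$. The integral of $(1-z^2)\varphi\,dz$ over the circle is real, so the residue theorem gives $\sum_jc_j(1-p_j^2)=0$. The $\iota$-even elements satisfy $c_{k+1-j}=-c_j$, so they span at most $\lfloor k/2\rfloor$ dimensions. The $\iota$-odd ones satisfy $c_{k+1-j}=c_j$ and span at most $\lceil k/2\rceil-1$ dimensions.

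Let $v\nu$ be $\pyr_n$-equivariant. If it is $\iota$-even, then after at most $\lfloor k/2\rfloor$ linear conditions we obtain $V$ as above, and $V|_D\in H_p\times H_{\rm odd}$. If it is $\iota$-odd, then after at most $\lceil k/2\rceil$ conditions we obtain $V$ whose horizontal part lies in $H_p$ and whose third component is even with $\int_\arc mV_3=0$. In both cases $Q(v)=2nB_m(V)\geq0$, by \eqref{eq:comparison}, Lemma~\ref{lem:min} and Proposition~\ref{prop:steklov}.

If equality holds, then $V=\Lambda x$ for a diagonal matrix $\Lambda$ by Lemma~\ref{lem:ground}. As in the proof of Proposition~\ref{prop:critical}, conformality makes $\Lambda$ a multiple of the identity. Since $V$ is tangent to $\partial\B^3$, it vanishes. So index plus nullity is at most $\lfloor k/2\rfloor$ on the even fields and at most $\lceil k/2\rceil$ on the odd ones. By Proposition~\ref{prop:lower}, both bounds are attained by the index alone.
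\end{proof}

\subsection{Morse index in genus one}

\begin{proposition}\label{prop:six}
If $(n,k)=(2,4)$, then $\Sigma$ has Morse index $6$ and nullity $3$.
\end{proposition}

\begin{proof}
We decompose functions according to their parities in $x_1,x_2,x_3$.

\emph{(a) Even in $x_1$ and $x_2$.} The index is $4$ and the nullity is $0$ by Proposition~\ref{prop:index}.

\emph{(b) Odd in $x_1$ and $x_2$.} The function $x_1\nu_2-x_2\nu_1$ is induced by a rotation and lies in the kernel of $Q$. It is positive in $D\setminus I$ by \eqref{eq:normal}. So the index is $0$ and the nullity is $1$.

\emph{(c) Odd in $x_1$ and $x_3$, even in $x_2$.} Conformally, $\Sigma$ is the double cover of the unit disc given by $y^2=\prod_j(z-p_j)(1-p_jz)$. A holomorphic quadratic differential which is odd under the deck transformation has the form $\psi(z)\,dz^2/y$ with $\psi$ holomorphic. Since $dz^2/y$ is real along the boundary, the boundary condition forces $\psi$ to be a real constant. Moreover, $dz^2/y$ is real over the imaginary axis, so its real part is even in $x_3$. Hence $vA$ is orthogonal to $\mathcal Q$ for every $v$ in the present class.

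Each component of the resulting field $V$ is odd in some coordinate, so it has mean zero on $\partial\Sigma$. By \eqref{eq:comparison} and Proposition~\ref{prop:steklov}, $Q(v)\geq0$. The kernel contains $x_1\nu_3-x_3\nu_1$, which is nonzero because $\Sigma$ is not a surface of revolution. The lowest eigenvalue on $D'$ is simple, so the index is $0$ and the nullity is $1$.

\emph{(d) Odd in $x_1$, even in $x_2$ and $x_3$.} Since $Q(\nu_1)<0$, the first eigenvalue is negative. Suppose that the second one is nonpositive. By \eqref{eq:triangle}, a second eigenfunction has a nodal domain in $D'$ which misses one side. Its restriction $v$ to that domain satisfies $Q(v)\leq0$. If the side lies in $I$ or $i\R$, then $v$ extends to a function in class (b) or (c), respectively. If it lies in $\arc$, then $v$ extends to a function in class (d) which vanishes on $\partial\Sigma$. On such functions $Q\geq0$ as well, because the Jacobi field $\nu_1$ has a sign on $\Sigma\cap\{x_1>0\}$ by \eqref{eq:normal}. In every case $v$ minimizes $Q$, so $\mathcal Lv=0$ in the interior of $D'$. This contradicts unique continuation. So the index is $1$ and the nullity is $0$.

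The same arguments apply to the two classes obtained from (c) and (d) by exchanging $x_1$ and $x_2$. In total the index is $4+2$ and the nullity is $1+2$.
\end{proof}

\section{Degeneration of conformal structures}\label{sec:degeneration}

The first lemma expresses that a balanced cluster of vertices gains energy when it is dilated.

\begin{lemma}\label{lem:virial}
Let $V$ be a wedge map on the upper half-plane with vertices $x_1<\dots<x_l$, where $l\geq2$, and with $|V(z)|\leq C(1+|z|)^{3/4}$. If the residues $c_j$ of $\varphi_V$ satisfy $\sum_jc_j=0$, then $\sum_jc_jx_j>0$.
\end{lemma}

\begin{proof}
We may assume that $x_l$ is positive. Let $\Pi_\pm$ be the product of the factors $z-x_j$ over the $l_\pm$ positive or negative vertices, respectively. With branches which are positive for large real $z$, set
\[
P_+=\Pi_+^{1-\gamma}\,\Pi_-^{\gamma}\,\partial_zV,\qquad P_-=\Pi_+^{\gamma}\,\Pi_-^{1-\gamma}\,\partial_z\bar V.
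\]
On an edge labelled $L$ we have $\partial_zV\in L$ and $\partial_z\bar V\in\bar L$, so $P_\pm$ are real on all edges. They are bounded near the vertices by Lemma~\ref{lem:vertex}. At infinity, $|\nabla V|=O(|z|^{-1/4})$ by interior estimates. Hence $P_\pm$ are real polynomials, and
\[
\varphi_V=\frac{4P_+P_-}{\Pi_+\Pi_-}=\sum_j\frac{c_j}{z-x_j}.
\]
By the inequality $f_1(0)>0$ in Lemma~\ref{lem:vertex}, the sign of $P_+$ alternates at the positive vertices and is positive at the rightmost one. Applying the same lemma to $\refl V$ gives this for $P_-$ at the negative vertices. So $\deg P_\pm\geq l_\pm-1$, and in case of equality the leading coefficient is positive. If $\sum_jc_j=0$, then $\deg(P_+P_-)\leq l-2$, so equality holds for both polynomials. Therefore $\sum_jc_jx_j=\lim_{z\to\infty}z^2\varphi_V>0$.
\end{proof}

Let $T_\varepsilon$ be the compact convex set of all $p\in T$ whose $k+1$ edges have length at least $\varepsilon$.

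\begin{proposition}\label{prop:compact}
There exists $\varepsilon_0>0$ with the following property. If $\varepsilon<\varepsilon_0$, $p\in T_\varepsilon$ and $u\in\M_p$ satisfy $\sk{c(u),p'-p}\leq0$ for all $p'\in T_\varepsilon$, then $c(u)=0$.
\end{proposition}

\begin{proof}
Call an edge \emph{short} if it has length $\varepsilon$. The vector $c(u)$ is tangent to $T$, so it suffices to show that no edge is short. We first record two estimates.

Let $X\colon I\to\R$ be any function with $X(\pm1)=0$ and $X(a)\leq X(b)$ for each short edge with endpoints $a<b$. Moving each $p_j$ with velocity $X(p_j)-X(-p_j)$ keeps $p$ in $T_\varepsilon$ for a short time. Hence
\begin{equation}\label{eq:kkt}
\sum_jc_j(u)X(p_j)\leq0.
\end{equation}
In particular, the residues sum to zero over any group of consecutive vertices which lies between two edges that are not short. Secondly, testing $B_m\geq0$ on $H_{\rm odd}$ with a logarithmic cutoff function gives
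\begin{equation}\label{eq:tail}
\int_{\arc\cap\{|z\mp1|<r\}}m\leq\frac C{|\log r|}\qquad\text{for }r<\tfrac12.
\end{equation}

Suppose that $\varepsilon_\ell\to0$ and that $p^\ell$ and $u^\ell=(w^\ell,h^\ell)$ satisfy the hypothesis and have a short edge. By symmetry we may assume that this edge has a vertex $q_\ell\geq0$. Let $M_\ell(r)$ be the maximum of $|w^\ell|$ on $D\cap\{|z-q_\ell|\leq r\}$. Choose $r_\ell\in[\varepsilon_\ell,2]$ which maximizes $r^{-3/4}M_\ell(r)$. We pass to subsequences freely.

Assume first that $r_\ell\to0$. The maps $V_\ell(z)=w^\ell(q_\ell+r_\ell z)/M_\ell(r_\ell)$ satisfy
\begin{equation}\label{eq:growth}
|V_\ell(z)|\leq\max\{|z|,\varepsilon_\ell/r_\ell\}^{3/4},\qquad\max_{|z|\leq1}|V_\ell|=1.
\end{equation}
Their domains converge to $\{\Im z\geq0,\ \Re z\leq d\}$, where $d=\lim(1-q_\ell)/r_\ell\in[0,\infty]$. By \eqref{eq:tail} and \eqref{eq:growth}, the boundary term on $\arc$ in the rescaled equation \eqref{eq:EL} tends to zero in $L^1_{\rm loc}$. Caccioppoli's inequality thus yields a weak $H^1_{\rm loc}$ limit $V$. If $d<\infty$, then $V$ satisfies the Neumann condition on $\{\Re z=d\}$, and we extend it evenly across this line. The convergence is smooth away from this line and from the limits of vertices.

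We claim that $V\not\equiv0$. Otherwise the traces of $|V_\ell|$ on the rescaled arcs $\arc$ tend to zero in $L^2_{\rm loc}$. They are monotone by Lemma~\ref{lem:monotone}, so they tend to zero locally uniformly. Extend $(|V_\ell|-\frac12)_+$ evenly across $\R$ and by zero across these arcs. The result is subharmonic on $\{|z|<2\}$ and tends to zero in $L^2$. By the mean value inequality, this contradicts \eqref{eq:growth}.

So $V$ is a wedge map on the upper half-plane. Its vertices are the points $x\neq d$ at which an odd number of vertices accumulate, together with their mirror images if $d<\infty$. The other singularities are removable since the energy is locally finite. The residue at a vertex $x<d$ is the limit of the sum of the residues of $\varphi_{V_\ell}$ at the vertices converging to $x$. Mirror images have opposite residues.

\emph{Case 1: $r_\ell\to0$ and $\lim\varepsilon_\ell/r_\ell>0$.} The rescaled vertices collide neither with each other nor with $d$. The short edge therefore gives rise to at least two vertices of $V$. Consider the group of all vertices with finite rescaled limit, and use functions $X$ which vanish outside this group. If $d=\infty$, we apply \eqref{eq:kkt} with $X=\pm1$ and with $X(x)=x-q_\ell$ on the group. If $d<\infty$, we take $X(x)=x-1$ and use the mirror symmetry. Either way, the residues of $\varphi_V$ satisfy $\sum c_j=0$ and $\sum c_jx_j\leq0$. This contradicts Lemma~\ref{lem:virial}.

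\emph{Case 2: $r_\ell\to0$ and $\varepsilon_\ell/r_\ell\to0$.} All residues of $\varphi_V$ vanish by \eqref{eq:kkt}, and $|V(z)|\leq|z|^{3/4}$ near $0$. By Lemma~\ref{lem:vertex}\,(i), $0$ is not a vertex. By part (iii) of that lemma, $V^\parallel\equiv0$ and $V$ has values in a line. By part (ii), $V$ has no vertices at all. So $V^\perp$ is harmonic, vanishes on $\R$ and grows sublinearly. Hence $V\equiv0$, a contradiction.

\emph{Case 3: $r_\ell$ is bounded away from zero.} Let $q_\ell\to q$, and let $(V,h)$ be the weak $H^1$ limit of $u^\ell$, without rescaling. Since $M_\ell\leq1$, we have $|V(z)|\leq C|z-q|^{3/4}$. Moreover, $V\not\equiv0$, because an odd function on $\arc$ with values $\pm1$ is not in $H^{1/2}$. As before, $V$ is a wedge map on $D\setminus\arc$ with vanishing residues.

If $q<1$, then $V^\parallel\equiv0$ as in Case~2. If $q=1$, consider $V^\parallel$ for the edge of $V$ which ends at $1$. Since $m_\ell\geq0$, its even extension across $I$ and $\arc$ is superharmonic near $1$. It is nonnegative and tends to zero at $1$, so again $V^\parallel\equiv0$. As in Case~2, $V$ has no vertices.

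Let $L$ be the label of the only edge of $V$. The edges of $p^\ell$ with the other label shrink to finitely many points. We test $B_{m_\ell}\geq0$ with a unit vector in $L$ times a logarithmic cutoff function which vanishes near these points. Together with \eqref{eq:tail}, this gives $2E(u^\ell)=\int_\arc m_\ell\to0$. So $V$ is constant. As $V^\parallel\equiv0$ and $V^\perp=0$ on $I$, we obtain the contradiction $V\equiv0$.
\end{proof}

\section{Existence, uniqueness and area estimates}\label{sec:proof}

We first translate the index computation into a statement about $F$.

\begin{lemma}\label{lem:max}
Every critical point $p\in T$ is a strict local maximum of $F$.
\end{lemma}

\begin{proof}
Let $u$ and $\Sigma$ be given by Proposition~\ref{prop:critical}. By Proposition~\ref{prop:index}, $Q$ is negative definite on a space $N$ of smooth $G$-equivariant normal fields with $\dim N=\dim T$. Extend these fields linearly to $G$-equivariant fields on $\B^3$ which are tangent to $\partial\B^3$, and let $\Phi_v$ be the time-one flow of $v\in N$.

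The Beltrami coefficient of the metric induced by $\Phi_v\circ u$, extended by reflection to the unit disc, depends smoothly on $v$ in $L^\infty$. Let $f_v$ be the corresponding quasiconformal self-map of the disc which fixes $0$ and $1$. By uniqueness it commutes with $z\mapsto\bar z$ and $z\mapsto z^*$. By \cite{AB}, the point $p(v)=(f_v(p_j))_j\in T$ is a $C^1$ function of $v$, and $p(0)=p$.

The map $u_v=\Phi_v\circ u\circ f_v^{-1}\in\mathcal A_{p(v)}$ is conformal. So there is $\kappa>0$ such that for small $v$
\[
F(p(v))\leq E(u_v)=\tfrac1{2n}\area(\Phi_v(\Sigma))\leq F(p)-\kappa|v|^2.
\]
On the other hand, \eqref{eq:var2} gives $F(p)\leq E(u_v)+C|p(v)-p|^2$. Thus $C|p(v)-p|^2\geq\kappa|v|^2$. Hence $v\mapsto p(v)$ is a local diffeomorphism at $0$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:deform}
Let $\varepsilon<\varepsilon_0$ and let $Z\subset T_\varepsilon$ be a compact set without critical points. There exist continuous maps $\Psi\colon T_\varepsilon\to T_\varepsilon$, arbitrarily close to the identity, which fix all critical points and satisfy $F\circ\Psi\geq F$, with strict inequality on $Z$.
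\end{lemma}

\begin{proof}
The set $U$ of noncritical points is open in $T_\varepsilon$ by Lemma~\ref{lem:variation}. Let $p\in U$. By Proposition~\ref{prop:compact}, for each $c\in c(\M_p)$ there is $p'\in T_\varepsilon$ with $\sk{c,p'-p}>0$. Both $c(\M_p)$ and $T_\varepsilon$ are compact and convex, so by the minimax theorem one $p'$ works for all $c$. By Lemma~\ref{lem:variation} it also works at all points near $p$. A partition of unity yields a continuous map $Y\colon U\to T_\varepsilon$ with $\sk{c,Y(p)-p}>0$ for all $p\in U$ and $c\in c(\M_p)$.

Let $\chi\in C_c(U,[0,1])$ equal $1$ on $Z$, and set $\Psi(p)=p+\tau\chi(p)(Y(p)-p)$. By compactness there is $\delta>0$ such that, for all small $\tau>0$, we have $\sk{c,Y(p)-p}\geq\delta$ whenever $p\in\operatorname{supp}\chi$ and $c\in c(\M_{\Psi(p)})$. Inequality \eqref{eq:var1}, based at $\Psi(p)$, then gives
\[
F(\Psi(p))\geq F(p)+\tfrac\pi2\delta\tau\chi(p)-C\tau^2\chi(p)^2.\qedhere
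\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $\varepsilon$, a maximum point of $F$ on $T_\varepsilon$ is critical by Lemma~\ref{lem:deform}. Suppose that $p^0\neq p^1$ are both critical, and choose $\varepsilon<\varepsilon_0$ with $p^0,p^1\in T_\varepsilon$. A nested intersection of compact connected sets is connected. So there is a largest $\lambda$ such that $p^0$ and $p^1$ lie in the same component $K$ of $T_\varepsilon\cap\{F\geq\lambda\}$. Since $K$ has no isolated points, Lemma~\ref{lem:max} shows that $Z=K\cap\{F=\lambda\}$ contains no critical point. With $\Psi$ as in Lemma~\ref{lem:deform}, the compact connected set $\Psi(K)\subset\{F>\lambda\}$ contains $p^0$ and $p^1$. This contradicts the choice of $\lambda$.

Hence $F$ has exactly one critical point, and Proposition~\ref{prop:critical} yields existence and uniqueness of $\Xi_{n,k}$. Properties (i), (ii) and (iv) are Lemma~\ref{lem:topology}, Proposition~\ref{prop:index} and Proposition~\ref{prop:steklov}. The area is less than $n\pi$ by Lemma~\ref{lem:min}\,(i).

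It remains to compare areas. We now write $F_k$ and $p^{(k)}$ for $F$ and its critical point. Let $O$ be a small open ball around $p^{(k+2)}$. By Lemma~\ref{lem:deform}, the maximum of $F_{k+2}$ on $T_\varepsilon\setminus O$ is attained on $\partial O$ for all small $\varepsilon$. Consider $p^\ell=(-t_\ell,p^{(k)},t_\ell)$ with $t_\ell\nearrow1$. If $(w,h)$ is a weak limit of corresponding minimizers, then $(\refl w,h)\in\mathcal A_{p^{(k)}}$. Using Lemma~\ref{lem:max}, we conclude that
\[
F_k(p^{(k)})\leq\limsup_{\ell\to\infty}F_{k+2}(p^\ell)\leq\max_{\partial O}F_{k+2}<F_{k+2}(p^{(k+2)}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
By Lemma~\ref{lem:topology} and Theorem~\ref{thm:main}, the three classes consist, up to isometry, of $\Xi_{2,4}$, $\Xi_{n,2}$ and $\Xi_{n,3}$, respectively. In particular, $\Theta$ is congruent to $\Xi_{2,4}$, and Proposition~\ref{prop:six} gives its index and nullity.
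\end{proof}

\end{document}
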